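\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[all, cmtip]{xy}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\makeatletter
\let\c@subsection\c@equation
\makeatother
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[equation]{Remark}

\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Sch}{{\mathbf{Sch}}}
\newcommand{\cdh}{{\rm cdh}}
\newcommand{\tp}{{\rm top}}
\newcommand{\uO}{\underline{\Omega}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\cd}{cd}
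\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator*{\holim}{holim}

\begin{document}
\title[Filtrations on $K_0$ of singular schemes]
{The topological and $\gamma$-filtrations on the $K$-theory of singular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
Grothendieck's $\gamma$-filtration on $K_0(X)$ is contained in the topological
filtration, which is defined by complexes with supports in general position.
The two agree rationally when $X$ is regular. We settle the question whether
they do so when $X$ is singular.

They agree for all quasi-projective schemes over a field of positive
characteristic, for all affine schemes of finite type over a field or over
$\Z$, and for quasi-projective arithmetic schemes with smooth generic fiber.
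They differ on a normal projective fivefold in characteristic zero. In fact,
every singular affine scheme of finite type over a field of characteristic
zero becomes a counterexample after multiplication by a suitable power of an
elliptic curve.
\end{quote}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}
This paper compares the $\gamma$-filtration on the Grothendieck group of a
singular scheme with the filtration by supports in general position. We
begin by recalling the problem and what is known about it. We then state the
results and explain how they are proved.

\subsection{The background}
Algebraic cycles on a singular scheme $X$ cannot in general be intersected.
The substitute for the Chow ring developed in \cite{SGA6} is the graded ring
of a filtration on $K_0(X)$, and there are two natural filtrations to use.
The $\gamma$-filtration $F^\bullet_\gamma$ is defined by exterior powers. It
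carries Chern classes and a Riemann-Roch theorem, but its definition says
nothing about subvarieties. The topological filtration $F^\bullet_\tp$
\cite[V, \S~3]{FL} is geometric. A class lies in $F^n_\tp$ if, for any
finitely many closed subvarieties of $X$, it can be represented by a complex
of vector bundles whose support meets each of them in codimension at least $n$.

Fulton and Lang \cite[V, Theorem~3.9]{FL} proved that
$F^n_\gamma \subset F^n_\tp$ on every Noetherian scheme with an ample line
bundle. Equality can fail because of torsion even on smooth varieties. The
comparison problem asks whether
\begin{equation}\label{eqn:problem}
F^n_\tp K_0(X)_\Q = F^n_\gamma K_0(X)_\Q .
\end{equation}
For regular schemes this is a classical theorem, going back to Grothendieck
(see \cite{SGA6}, \cite[VI, \S~5]{FL} and \cite{GS}). The same methods apply
when $n$ exceeds the dimension of the singular locus, because the supports can
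then be kept in the regular locus. This covers 0-cycles on reduced varieties,
for which Levine \cite{Levine} has proved a Riemann-Roch theorem without
denominators.

To our knowledge, \eqref{eqn:problem} has been neither proved nor refuted
once the supports are forced to meet the singular locus. The regular proof
rests on the fact that a complex supported in codimension $n$ has Adams weights
at least $n$. The example of Dutta, Hochster and McLaughlin \cite{DHM} shows
that this fails over singular local rings. A different coniveau filtration for
singular schemes was introduced by Park and Pelaez \cite{PP}.

The problem also has a motivic meaning. The rational graded pieces of
$F^\bullet_\gamma$ are the groups $H^{2n}(X,\Q(n))$ of Elmanto-Morrow
\cite{EM} and Bouis \cite{Bouis}. Little is known about how these groups
relate to subvarieties of codimension $n$, as the introductions of \cite{EM}
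and \cite{Levine} point out.

\subsection{Summary of main results}
We show that the only obstruction to \eqref{eqn:problem} comes from the
coherent cohomology of the singular locus in characteristic zero. The equality
therefore holds, with no restriction on the singularities, in positive
characteristic and on affine schemes. In these cases we also obtain a moving
lemma: up to torsion, general position with respect to one fixed family of
subvarieties implies movability with respect to all families.

We then show that the obstruction does occur, and that no local condition
short of smoothness removes it. Nodes and quotient singularities already give
projective counterexamples. We find the least dimension of a counterexample,
and we give optimal bounds for the gap between the filtrations, both in general
and for local complete intersections.

\subsection{Statements of main results}
Let $R$ be a field or $\Z$, and let $X$ be a quasi-projective $R$-scheme.
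Write $X_\Q = X \times_{\Spec \Z} \Spec \Q$, and let $\Sigma$ be the singular
locus of $X_\Q$ with its reduced structure. Thus $\Sigma$ is empty if $R$ has
positive characteristic. Let $\cd(\Sigma)$ be the least $c \ge 0$ such that
quasi-coherent sheaves on $\Sigma$ have no cohomology above degree $c$.

\begin{thm}\label{thm:MT-1}
Assume that $\cd(\Sigma) \le 1$ or $\dim(\Sigma) \le 2$. This is the case if
$R$ has positive characteristic, if $X$ is affine, or if $X_\Q$ is smooth.
\begin{enumerate}
\item
$F^n_\tp K_0(X)_\Q = F^n_\gamma K_0(X)_\Q$ for every $n \ge 0$.
\item
$\Gr^n_\tp K_0(X)_\Q \cong H^{2n}(X, \Q(n))$ for every $n \ge 0$.
\item
There is a finite family $\sY_0$ of irreducible closed subsets of $X$ with
the following property. If the support of a perfect complex meets every member
of $\sY_0$ in codimension at least $n$, then a positive multiple of its class
lies in $F^n_\tp K_0(X)$.
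\end{enumerate}
\end{thm}

In the next two theorems, $k$ is any field of characteristic zero and $E$ is
any elliptic curve over $\Q$. For a $k$-scheme $W$, we write $W \times E^m$
for $W \times_k E^m_k$.

\begin{thm}\label{thm:MT-2}
Let $W$ be a quasi-projective $k$-scheme whose singular locus is affine and
not empty. There is an integer $t$ such that, for infinitely many $j > t$,
\[
F^{2j-t}_\tp K_0(W \times E^{2j-t})_\Q \not\subset
F^{j+1}_\gamma K_0(W \times E^{2j-t})_\Q .
\]
In particular, an affine scheme $W$ of finite type over $k$ is smooth if and
only if \eqref{eqn:problem} holds on $W \times E^m$ for all $m$ and $n$.
\end{thm}

\begin{thm}\label{thm:MT-3}
Let $X$ be any quasi-projective $R$-scheme.
\begin{enumerate}
\item
The equality \eqref{eqn:problem} holds for $n \le 2$. On the normal projective
variety $\P(1,1,4)_k \times E^m$, one has
$F^m_\tp \otimes \Q \not\subset F^3_\gamma \otimes \Q$ for $m = 3$ and for
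infinitely many other $m$.
\item
If $X_\Q$ is a local complete intersection, then
$F^{2j}_\tp K_0(X)_\Q \subset F^{j+1}_\gamma K_0(X)_\Q$ for all $j \ge 1$.
For every $j \ge 2$, this becomes false if $2j$ is replaced by $2j-1$.
\item
The least dimension of a quasi-projective $k$-scheme on which
\eqref{eqn:problem} fails is three. It is four among reduced schemes and five
among normal schemes.
\end{enumerate}
\end{thm}

\subsection{Outline of proofs}
Rational motivic cohomology is built from a $cdh$-local part and a part
described by differential forms. We recall this in \S~\ref{sec:review}. It is
due to \cite{EM} and \cite{Bouis}, and refines \cite{CHSW} and \cite{CHW}.

In \S~\ref{sec:purity} we prove a purity theorem for the $cdh$-local part. It
vanishes in weights below $n$ when the support meets the strata of a suitable
stratification in codimension at least $n$. The reduction to regular schemes
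uses blow-ups, alterations and finite flat traces, in the way they are used by
Krishna and Pelaez \cite[\S~6]{KP} for a vanishing theorem with supports in
high degrees.

We study the other part in \S~\ref{sec:deRham}. In weight $j$ it is an
iterated extension of $j$ complexes with quasi-coherent cohomology supported on
$\Sigma$. A depth estimate and Deligne's d\'ecalage \cite{Deligne} then give
the comparison theorem in \S~\ref{sec:comparison}.

The counterexamples are constructed in \S~\ref{sec:movable} and
\S~\ref{sec:sharp}. We multiply a homology class of an exterior power of the
cotangent complex of $W$ by a class in $H^m(E^m, \sO)$. The first factor
controls the weight. The second vanishes off any closed point, which makes the
product movable. The non-vanishing uses a cycle known from the Hochschild
homology criterion for smoothness \cite{AV}, \cite{BACH}, together with a
countability argument of Gray \cite{Gray} (see also \cite{Emmanouil}). Low
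weights in the higher $K$-theory of singular rings were found by Feigin and
Tsygan \cite{FT}. The weights for $W = \Spec k[\epsilon]$, our simplest example,
are known from infinitesimal $K$-theory \cite{CHW}, \cite{DHY}.

\section{Review of filtrations and motivic cohomology}\label{sec:review}
Here we set up the language of general position and state the results on
motivic cohomology that the proofs require.

\subsection{Definitions and Notation}
Let $\Sch_R$ denote the category of separated $R$-schemes of finite type. We
write $K$ for the non-connective $K$-theory of perfect complexes \cite{TT} and
$KH$ for homotopy $K$-theory \cite{Weibel}. Complexes are graded
cohomologically, except when indexed by subscripts. Sheaves of complexes,
fibers and exterior powers are taken in the derived sense. For a Zariski sheaf
of complexes $M$ and a closed subset $Z \subset X$, we put
$R\Gamma_Z(X,M) = \fib(M(X) \to M(X \setminus Z))$. Our schemes have finite
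Zariski cohomological dimension, so hypercohomology spectral sequences converge
for unbounded complexes as well.

A \emph{family} on $X$ is a finite set $\sY$ of irreducible closed subsets,
each with its reduced structure. For a closed subset $Z \subset X$, set
\[
\codim_\sY(Z) = \inf \{\dim \sO_{Y,z} \mid Y \in \sY,\ z \in Z \cap Y\},
\]
where $\inf \emptyset = \infty$. Enlarging $\sY$ can only decrease this number.

\begin{lem}\label{lem:pullback}
Let $f: T \to X$ be a morphism in $\Sch_R$ and let $\sY'$ be a family on $T$.
There is a family $\sY$ on $X$ such that
$\codim_{\sY'}(f^{-1}Z) \ge \codim_\sY(Z)$ for all closed $Z \subset X$.
\end{lem}
\begin{proof}
Treating the members of $\sY'$ one at a time, we may assume that $T$ is
integral and $\sY' = \{T\}$. By generic flatness, $X$ is a finite disjoint
union of integral locally closed subschemes $S$ over which $T_S$ is flat. Let
$\sY$ consist of their closures. If $t \in T$ lies over $z \in Z \cap S$, then
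$\dim \sO_{T,t} \ge \dim \sO_{T_S,t} \ge \dim \sO_{S,z} \ge \codim_\sY(Z)$.
\end{proof}

\subsection{The two filtrations}
Let $X$ be quasi-projective over $R$. Every perfect complex on $X$ is
quasi-isomorphic to a bounded complex of vector bundles. By the localization
theorem of \cite{TT}, a class in $K_0(X)$ is represented by such a complex
acyclic off $Z$ exactly when it vanishes in $K_0(X \setminus Z)$. The
definition of \cite[V, \S~3]{FL} can therefore be stated as follows.

\begin{defn}\label{defn:top}
A class $x \in K_0(X)$ lies in $F^n_\tp K_0(X)$ if, for every family $\sY$ on
$X$, there is a closed subset $Z$ with $\codim_\sY(Z) \ge n$ and
$x|_{X \setminus Z} = 0$.
\end{defn}

Let $K_0(X)^{(j)} \subset K_0(X)_\Q$ be the subspace of weight $j$, on which
each Adams operation $\psi^a$ acts by $a^j$. By \cite[III, \S~3 and V, \S~3]{FL},
\begin{equation}\label{eqn:FL}
F^n_\gamma K_0(X)_\Q = \bigoplus_{j \ge n} K_0(X)^{(j)}
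\qquad \mbox{and} \qquad
F^n_\gamma K_0(X) \subset F^n_\tp K_0(X).
\end{equation}

\subsection{Some known results in motivic cohomology}
For a $\Q$-scheme $X$, let $L^i_X$ be the $i$-th exterior power of the
cotangent complex $L_{X/\Q}$. Let $F^\bullet D(X)$ be the Hodge-completed
derived de Rham cohomology of $X$ over $\Q$, with its Hodge filtration. This
filtration is complete and has graded pieces $R\Gamma(X, L^i_X)[-i]$. A
subscript $\cdh$ denotes sheafification for the $cdh$-topology.

The following is contained in \cite[Theorems~1.1, 1.4 and 1.6]{EM} for schemes
over a field. The extension to all schemes is \cite[Theorems~B, C and D]{Bouis},
which we need only when $R = \Z$.

\begin{thm}\label{thm:EM}
There are Nisnevich sheaves of complexes $\Q(j)$, for $j \ge 0$, on
quasi-compact quasi-separated schemes, with the following properties.
\begin{enumerate}
\item
There is a natural equivalence $K(X)_\Q \simeq \bigoplus_j \Q(j)(X)[2j]$. It
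induces the decomposition into Adams eigenspaces, so that
$H^{2j}(X, \Q(j)) = K_0(X)^{(j)}$.
\item
On smooth schemes over a field, $\Q(j)[2j]$ is Bloch's cycle complex
$z^j(-,\bullet)_\Q$.
\item
There is a natural homotopy Cartesian square
\[
\xymatrix@R=1pc{
\Q(j)(X) \ar[r] \ar[d] & F^jD(X_\Q) \ar[d] \\
\Q(j)_\cdh(X) \ar[r] & F^jD_\cdh(X_\Q).}
\]
\item
$\Q(0)$ is a $cdh$-sheaf.
\end{enumerate}
\end{thm}

On Noetherian schemes of finite dimension, $KH$ is the $cdh$-sheafification of
$K$ by \cite{KST}. So (1) gives a natural equivalence
\begin{equation}\label{eqn:KH}
KH(X)_\Q \simeq \bigoplus_j \Q(j)_\cdh(X)[2j].
\end{equation}
We denote the common vertical fiber of the square in (3) by
\begin{equation}\label{eqn:N}
\sN_j(X) = \fib\big(\Q(j)(X) \to \Q(j)_\cdh(X)\big) \simeq
\fib\big(F^jD(X_\Q) \to F^jD_\cdh(X_\Q)\big).
\end{equation}
Then $\sN_j(X) \simeq \sN_j(X_\Q)$ and $\sN_0 = 0$. Moreover $\sN_j$ vanishes on
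regular schemes, since $K = KH$ on them.

On $\Q$-schemes, the fiber of $K \to KH$ is already rational \cite{Weibel}.
Hence
\begin{equation}\label{eqn:fiber}
\fib\big(K(X) \to KH(X)\big) \simeq \bigoplus_j \sN_j(X)[2j]
\end{equation}
for such $X$. In particular, the map $H^{2j}(X, \sN_j) \to K_0(X)^{(j)}$ lifts
naturally to a map $H^{2j}(X, \sN_j) \to K_0(X)$.

\section{Purity for $cdh$-motivic cohomology}\label{sec:purity}
We prove that supports in general position carry no $cdh$-motivic cohomology of
low weight. This holds in all degrees and all characteristics.

\subsection{Regular schemes}
The following is well known for Adams eigenspaces. We include a proof that uses
only Theorem~\ref{thm:EM}.

\begin{lem}\label{lem:regular}
Let $X \in \Sch_R$ be regular and let $Z \subset X$ be closed of codimension
greater than $j$. Then $R\Gamma_Z(X, \Q(j)_\cdh) = 0$.
\end{lem}
\begin{proof}
We may replace $\Q(j)_\cdh$ by $\Q(j)$. By Noetherian induction, assume the
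lemma for all proper closed subsets of $Z$. Let $z$ be a generic point of $Z$.
For every open neighborhood $U$ of $z$, the inductive hypothesis for
$Z \setminus U$ gives
$R\Gamma_Z(X, \Q(j)) \simeq R\Gamma_{Z \cap U}(U, \Q(j))$. Being a natural
summand of $K_\Q$, the functor $\Q(j)$ is continuous. Passing to the limit, we
may take $X = \Spec A$ and $Z = \Spec \kappa$, where $A$ is a regular local ring
of dimension $d > j$ with residue field $\kappa$.

Let $a_1, \ldots, a_d$ be a regular system of parameters, and consider the
deformation to the normal cone
\[
B = A[s, u_1, \ldots, u_d]/(su_1 - a_1, \ldots, su_d - a_d).
\]
This is a regular ring, and $u_1 = \cdots = u_d = 0$ defines
$\A^1_\kappa \subset \Spec B$. The fibers of the pair $(\Spec B, \A^1_\kappa)$
at $s = 1$ and $s = 0$ are $(X, Z)$ and $(\A^d_\kappa, 0)$. By d\'evissage and
Tor-independent base change, the two restriction maps on $K$-theory with
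supports are identified with the evaluation maps $K(\A^1_\kappa) \to K(\kappa)$.
They are therefore equivalences.

Restriction respects the decomposition of Theorem~\ref{thm:EM}(1), so
$R\Gamma_Z(X, \Q(j)) \simeq R\Gamma_{\{0\}}(\A^d_\kappa, \Q(j))$. By
Theorem~\ref{thm:EM}(2) and Bloch's localization theorem \cite{Bloch}, the last
complex is a shift of $z^{j-d}(\Spec \kappa, \bullet)_\Q = 0$.
\end{proof}

\subsection{Singular schemes}
On a singular scheme, codimension has to be measured along finitely many
subvarieties.

\begin{thm}\label{thm:purity}
Every $X \in \Sch_R$ has a family $\sY$ such that
$R\Gamma_Z(X, \Q(j)_\cdh) = 0$ for all closed $Z \subset X$ and all
$j < \codim_\sY(Z)$.
\end{thm}
\begin{proof}
For $f: T \to X$ in $\Sch_R$, say that $T$ is \emph{pure over $X$} if there is a
family $\sY$ on $X$ such that $R\Gamma_{f^{-1}Z}(T, \Q(j)_\cdh) = 0$ whenever
$j < \codim_\sY(Z)$. We must show that $X$ is pure over itself. The notion has
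three properties.

(a) If $T$ is pure over itself, then it is pure over $X$. This follows from
Lemma~\ref{lem:pullback}.

(b) If three corners of an abstract blow-up square of $X$-schemes are pure over
$X$, then so is the fourth. Indeed, the square remains an abstract blow-up
square over $X \setminus Z$. By $cdh$-descent, cohomology with supports takes it
to a homotopy Cartesian square. We can then use the union of the three families.

(c) If $g: T' \to T$ is finite, flat and surjective, and $T'$ is pure over $X$,
then so is $T$. Indeed, on rational $KH$-groups with supports in $f^{-1}Z$, the
map $g_*g^*$ is multiplication by $[g_*\sO_{T'}]$. This class has positive rank
everywhere, so it is a unit in $K_0(T)_\Q$. Hence $g^*$ is injective. It
respects \eqref{eqn:KH}, so it is injective in each weight.

We now use induction on $\dim(X)$. By (a), every $X$-scheme of smaller dimension
is pure over $X$. A $cdh$-sheaf is insensitive to nilpotents, so we may assume
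that $X$ is reduced. Applying (a) and (b) to the disjoint union of the
irreducible components, we may assume that $X$ is integral.

By de Jong \cite[Theorems~4.1 and 8.2]{dJ}, there is a proper, surjective and
generically finite map $T \to X$ with $T$ regular and integral. By
Raynaud-Gruson \cite[5.2.2]{RG}, there is a blow-up $X' \to X$ with nowhere
dense center such that the strict transform $T'$ of $T$ is finite, flat and
surjective over $X'$. The map $T' \to T$ is also a blow-up with nowhere dense
center. The centers and exceptional loci of both blow-ups have dimension less
than $\dim(X)$.

Lemma~\ref{lem:regular} and (a) show that $T$ is pure over $X$. Then $T'$ is
pure over $X$ by (b), $X'$ is pure over $X$ by (c), and $X$ is pure over itself
by (b).
\end{proof}

\section{The de Rham part of motivic cohomology}\label{sec:deRham}
Throughout this section, $k$ is a field of characteristic zero and
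$X \in \Sch_k$ has singular locus $\Sigma$. We describe $\sN_j$ as a complex of
Zariski sheaves on $X$ and prove two lemmas that control its cohomology with
supports.

\subsection{The Hodge tower}
Let $\uO^i_X$ be the restriction of $(L^i)_\cdh$ to the Zariski site of $X$.
Define complexes of $\sO_X$-modules, contravariant in $X$, by
\[
C^i_X = \fib(L^i_X \to \uO^i_X), \qquad G^i_X = C^i_X[-i-1].
\]
We omit $X$ from the notation when it is clear. The Hodge filtration and
\eqref{eqn:N} give distinguished triangles
\begin{equation}\label{eqn:tower}
G^{j-1} \to \sN_j \to \sN_{j-1}.
\end{equation}
Thus $\sN_j$ has a finite decreasing filtration with graded pieces
$G^0, \ldots, G^{j-1}$. The connecting maps need not be $\sO_X$-linear.

\begin{lem}\label{lem:structure}
The following hold for all $i, j \ge 0$ and $b \in \Z$.
\begin{enumerate}
\item
$F^jD_\cdh(X)$ lies in degrees $\ge j$, and $\holim_j \sN_j(X) = 0$.
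\item
The sheaf $\sH^b(C^i)$ is quasi-coherent and supported on $\Sigma$. It vanishes
for $b \gg 0$, and equals $\sH^b(L^i)$ for $b < 0$.
\item
The sheaf $\sH^b(C^i)$ is coherent if $k$ is finitely generated over $\Q$. In
general it is a direct sum of copies of finitely many coherent sheaves.
\end{enumerate}
\end{lem}
\begin{proof}
If $X$ is smooth, all $\sN_j$ vanish on it. So $C^i = 0$,
$\uO^i_X = \Omega^i_{X/\Q}$ and
$F^jD_\cdh(X) = R\Gamma(X, \Omega^{\ge j}_{X/\Q})$. This gives the assertion on
supports.

In general, choose a resolution $\pi: X' \to X_{\rm red}$ that is an isomorphism
off a nowhere dense closed subset $S$, with $S' = \pi^{-1}S$ nowhere dense. By
$cdh$-descent,
\[
\uO^i_X \simeq \fib\big(R\pi_*\uO^i_{X'} \oplus \uO^i_S \to R\pi_*\uO^i_{S'}\big),
\]
and there is a similar formula for $F^jD_\cdh(X)$. Induction on the dimension
shows that $F^jD_\cdh(X)$ lies in degrees $\ge j$. It also shows that $\uO^i_X$
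is bounded, lies in degrees $\ge 0$ and has quasi-coherent cohomology. If $k$ is
finitely generated, the cohomology sheaves of $\uO^i_X$ and $L^i_X$ are
coherent. Since $F^\bullet D(X)$ is complete, we obtain (1), (2) and the first
part of (3).

For the rest, write $X = X_0 \otimes_{k_0} k$ with $k_0$ finitely generated.
Choose a complement $V$ of $\Omega^1_{k_0/\Q} \otimes_{k_0} k$ in
$\Omega^1_{k/\Q}$. For $T_0 \in \Sch_{k_0}$ and $T = T_0 \otimes_{k_0} k$, this
choice splits the transitivity triangle of $T \to T_0 \to \Spec \Q$. Hence
\[
\bigoplus_{a=0}^i L^a_{T_0} \otimes_{k_0} \wedge^{i-a}_k V
\xrightarrow{\simeq} L^i_T,
\]
naturally in $T_0$. The functor $T_0 \mapsto R\Gamma(T, \uO^i_T)$ is a
$cdh$-sheaf, so there is a compatible map with $\uO$ in place of $L$. It is an
equivalence for smooth $T_0$, and hence for all $T_0$ by the same induction.
Therefore $C^i_X \simeq \bigoplus_a C^a_{X_0} \otimes_{k_0} \wedge^{i-a}_k V$,
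which proves (3).
\end{proof}

\subsection{Depth and truncation}
The first lemma is the coherent counterpart of Theorem~\ref{thm:purity}.

\begin{lem}\label{lem:depth}
Let $M$ be a direct sum of copies of finitely many coherent sheaves on $X$.
There is a family $\sY$ such that $H^s_Z(X, M) = 0$ for all closed $Z$ and all
$s < \codim_\sY(Z)$.
\end{lem}
\begin{proof}
Cohomology with supports commutes with direct sums, so we may assume that $M$ is
coherent. Cover $X$ by finitely many affine opens $U$, and embed each in an
affine space $P$. Let $\sY$ consist of the closures in $X$ of the irreducible
components of the supports of all the sheaves ${\mathcal E}xt^r_P(M|_U, \sO_P)$.

Let $z \in Z \cap U$ with $M_z \ne 0$, and let $r$ be the projective dimension
of $M_z$ over $\sO_{P,z}$. Then $z$ lies on a component $Y$ of the support of
${\mathcal E}xt^r_P(M|_U, \sO_P)$, and $Y$ has codimension at least $r$ in $P$.
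The Auslander-Buchsbaum formula gives
\[
\depth M_z = \dim \sO_{P,z} - r \ge \dim \sO_{Y,z} \ge \codim_\sY(Z).
\]
Local cohomology vanishes below the depth \cite[\S~3]{Hartshorne}, so we are done.
\end{proof}

The second lemma is a form of d\'ecalage \cite[1.3.3]{Deligne}.

\begin{lem}\label{lem:decalage}
Let $N$ be a complex of abelian sheaves with a filtration
$N = F^0 \supset \cdots \supset F^j = 0$ and graded pieces $G^i = F^i/F^{i+1}$.
For every $q \in \Z$, there is a distinguished triangle $N' \to N \to N''$ in
which $N'$ is an iterated extension of the complexes $\tau^{\le q+i}G^i$, and
$N''$ is an iterated extension of the complexes $\tau^{> q+i}G^i$.
\end{lem}
\begin{proof}
We use induction on $j$, the case $j = 0$ being trivial. The statement for $F^1$
and $q+1$ gives a triangle $A' \to F^1 \to A''$, with $A''$ in degrees $> q+1$.
The complex $N$ is the cone of a map $G^0[-1] \to F^1$. The composite
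$(\tau^{\le q}G^0)[-1] \to F^1 \to A''$ is zero, because its source lies in
degrees $\le q+1$. We thus get a commutative square
\[
\xymatrix@R=1pc{
(\tau^{\le q}G^0)[-1] \ar[r] \ar[d] & A' \ar[d] \\
G^0[-1] \ar[r] & F^1.}
\]
Let $N'$ be the cone of the upper row. The $3 \times 3$ lemma gives a map
$N' \to N$ whose cone is an extension of $\tau^{> q}G^0$ by $A''$.
\end{proof}

\section{The comparison theorem}\label{sec:comparison}
We return to a quasi-projective scheme $X$ over a field or over $\Z$, and let
$\Sigma$ be the singular locus of $X_\Q$. All our positive results follow from
one injectivity statement.

\begin{thm}\label{thm:injective}
There is a family $\sY_0$ on $X$ with the following property. Let
$0 \le j < n$, and let $Z \subset X$ be closed with $\codim_{\sY_0}(Z) \ge n$.
Then the restriction map
\[
K_0(X)^{(j)} \to K_0(X \setminus Z)^{(j)}
\]
is injective in each of the following cases.
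\begin{enumerate}
\item $n > \dim(\Sigma)$.
\item $j \le 1$.
\item $X_\Q$ is a local complete intersection and $2j \le n$.
\item $j + \cd(\Sigma) \le n$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $\sigma = \dim(\Sigma)$, with $\sigma = -1$ if $\Sigma$ is empty. By
Lemma~\ref{lem:structure}, only finitely many of the sheaves
\begin{equation}\label{eqn:list}
\sH^b(C^i_{X_\Q}), \qquad 0 \le i < \sigma, \quad b > -\sigma,
\end{equation}
are non-zero, and Lemma~\ref{lem:depth} gives a family on $X_\Q$ for each of
them. Let $\sY_0$ consist of the closures in $X$ of the members of these
families, the closures of the components of $\Sigma$, and the members of a
family given by Theorem~\ref{thm:purity}. Write $Z$ also for $Z \cap X_\Q$.

The kernel of the restriction map is the image of $H^{2j}_Z(X, \Q(j))$. By
Theorem~\ref{thm:purity} and \eqref{eqn:N}, the map
$H^{2j}_Z(X_\Q, \sN_j) \to H^{2j}_Z(X, \Q(j))$ is an isomorphism. It therefore
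suffices to show that
\begin{equation}\label{eqn:forget}
H^{2j}_Z(X_\Q, \sN_j) \to H^{2j}(X_\Q, \sN_j)
\end{equation}
is zero. In case (1), $Z$ does not meet $\Sigma$, so the source vanishes. We
assume from now on that $n \le \sigma$.

Put $q = 2j - n$. We claim that
\begin{equation}\label{eqn:high}
H^{2j}_Z(X_\Q, \tau^{> q'}G^i) = 0 \qquad \mbox{for } 0 \le i < j
\mbox{ and } q' \ge q.
\end{equation}
Let $a > q$. The sheaf $\sH^a(G^i) = \sH^{a-i-1}(C^i)$ occurs in
\eqref{eqn:list}, because $a - i - 1 \ge j - n + 1 > -\sigma$. Since
$2j - a < n$, Lemma~\ref{lem:depth} gives $H^{2j-a}_Z(X_\Q, \sH^a(G^i)) = 0$.
The hypercohomology spectral sequence now proves \eqref{eqn:high}.

In cases (2) and (3) we may assume $j \ge 1$, as $\sN_0 = 0$. Then $q \le 0$.
The complex $G^0$ always lies in degrees $\ge 1$. If $X_\Q$ is a local complete
intersection, then $L^i$ has Tor-amplitude in $[-i,0]$, so every $G^i$ lies in
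degrees $\ge 1$ by Lemma~\ref{lem:structure}(2). In both cases
$G^i = \tau^{>q}G^i$ for all $i < j$. By \eqref{eqn:tower} and
\eqref{eqn:high}, the source of \eqref{eqn:forget} vanishes.

In case (4), let $N' \to \sN_j \to N''$ be the triangle of
Lemma~\ref{lem:decalage}. By \eqref{eqn:high}, $H^{2j}_Z(X_\Q, N'') = 0$. So the
image of \eqref{eqn:forget} is contained in the image of $H^{2j}(X_\Q, N')$.

A quasi-coherent sheaf supported on $\Sigma$ is a filtered union of coherent
sheaves, each of which is an iterated extension of $\sO_\Sigma$-modules. It thus
has no cohomology above degree $\cd(\Sigma)$. For $i < j$, the hypercohomology
of $\tau^{\le q+i}G^i$ therefore vanishes above degree
\[
q + j - 1 + \cd(\Sigma) = 2j - 1 + (j + \cd(\Sigma) - n) \le 2j-1.
\]
Hence $H^{2j}(X_\Q, N') = 0$, and \eqref{eqn:forget} is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MT-1}]
Theorem~\ref{thm:injective} applies to every pair $j < n$. If
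$\cd(\Sigma) \le 1$, we are in its case (4). If $\dim(\Sigma) \le 2$, we are in
case (1) for $n \ge 3$ and in case (2) for $n \le 2$.

Suppose that $x \in K_0(X)$ vanishes off a closed subset $Z$ with
$\codim_{\sY_0}(Z) \ge n$. Each weight component of $x$ then vanishes off $Z$.
So the components of weight less than $n$ are zero, and
$x \in F^n_\gamma K_0(X)_\Q$. Together with \eqref{eqn:FL}, this proves (1) and
(3). Part (2) follows from (1), \eqref{eqn:FL} and Theorem~\ref{thm:EM}(1).
\end{proof}

\section{Movable classes of low weight}\label{sec:movable}
From now on, $k$ has characteristic zero and $W$ is a quasi-projective
$k$-scheme. We give a criterion for \eqref{eqn:problem} to fail on
$W \times E^m$, and then verify it for arbitrary singularities.

\subsection{The product construction}
The criterion is a condition on the Hodge tower \eqref{eqn:tower}.

\begin{defn}\label{defn:active}
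A pair of integers $(j,t)$ with $j \ge 1$ and $t < j$ is \emph{active} for $W$
if the map $H^t(W, G^{j-1}) \to H^t(W, \sN_j)$ is not zero.
\end{defn}

\begin{lem}\label{lem:basechange}
A pair that is active for $W$ is active for $W_{k'}$, for every field extension
$k'/k$.
\end{lem}
\begin{proof}
It suffices to show that $H^t(W, \sN_j) \to H^t(W_{k'}, \sN_j)$ is injective. By
\eqref{eqn:fiber}, it is enough to prove this for the homotopy groups of
$\fib(K \to KH)$. By continuity, a class that dies over $k'$ dies over a
finitely generated $k$-subalgebra of $k'$. It then dies over the residue field
of a maximal ideal of that algebra, which is finite over $k$. The transfer shows
that the class is torsion, and hence zero.
\end{proof}

\begin{prop}\label{prop:product}
Let $(j,t)$ be active for $W$. Put $m = 2j - t$ and $X = W \times E^m$. Then
$F^m_\tp K_0(X)$ contains a class whose image in $K_0(X)_\Q$ is non-zero and has
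weight $j$. In particular,
$F^m_\tp K_0(X)_\Q \not\subset F^{j+1}_\gamma K_0(X)_\Q$. Since $m > j$, the
equality \eqref{eqn:problem} fails for $n = m$.
\end{prop}
\begin{proof}
Put $Y = E^m$, so that $X = W \times_\Q Y$, and let $p: X \to W$ be the
projection. Choose $\alpha \in H^t(W, G^{j-1})$ with non-zero image in
$H^t(W, \sN_j)$, and choose $0 \ne \eta \in H^m(Y, \sO_Y)$. As $G^{j-1}_X$ is a
complex of $\sO_X$-modules, we can form
\[
\xi = p^*\alpha \cdot \eta \in H^{2j}(X, G^{j-1}_X).
\]
Let $x$ be the image of $\xi$ under
$H^{2j}(X, G^{j-1}) \to H^{2j}(X, \sN_j) \to K_0(X)$, where the last map comes
from \eqref{eqn:fiber}. Its image in $K_0(X)_\Q$ has weight $j$.

We first show that $x \in F^m_\tp K_0(X)$. Let $\sY'$ be a family on $X$. Apply
Lemma~\ref{lem:pullback} to $f: X \to Y_k$ to get a family $\sY$ on $Y_k$.
Choose a closed point $y \in Y_k$ that lies on no member of $\sY$ other than
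$Y_k$. Then $\codim_{\sY'}(f^{-1}(y)) \ge m$. The variety $Y_k \setminus \{y\}$
is irreducible of dimension $m$ and is not proper. So
$H^m(Y_k \setminus \{y\}, \sO) = 0$ by Lichtenbaum's theorem
\cite[Theorem~6.9]{Hartshorne}. Hence $\xi$ vanishes off $f^{-1}(y)$, and so
does $x$.

It remains to show that $x \ne 0$ in $H^{2j}(X, \Q(j))$. We compute its image
under the map to $H^{2j}(F^jD(X))$ of Theorem~\ref{thm:EM}(3). Up to sign, the
composite $G^{j-1} \to \sN_j \to F^jD$ equals
\[
G^{j-1} \to L^{j-1}[-j] \xrightarrow{\partial} F^jD,
\]
where $\partial$ is the connecting map of the Hodge filtration. Let $\bar\alpha$
be the image of $\alpha$ in $H^t(W, L^{j-1}[-j])$. The image of $x$ is then
$\pm\partial(p^*\bar\alpha \cdot \eta)$. Since $t < j$,
Lemma~\ref{lem:structure}(1) gives $H^{t-1}(F^jD_\cdh(W)) = 0$. So
$H^t(W, \sN_j) \to H^t(F^jD(W))$ is injective, and $\partial\bar\alpha \ne 0$.

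Let $F^\bullet D(X/Y)$ be the Hodge-completed derived de Rham cohomology of $X$
relative to $Y$. There are maps of filtered complexes
\[
F^\bullet D(X) \to F^\bullet D(X/Y) \leftarrow
F^\bullet D(W) \otimes_\Q R\Gamma(Y, \sO_Y).
\]
On graded pieces, the first is induced by the $\sO_X$-linear projections
$L^i_X \to \wedge^i L_{X/Y} = p^*L^i_W$, and the second is the K\"unneth
isomorphism. All three filtrations are complete, since $R\Gamma(Y, \sO_Y)$ is a
perfect complex over $\Q$. The second map is therefore an equivalence. Filtered
maps commute with $\partial$, so $\partial(p^*\bar\alpha \cdot \eta)$ is sent to
\[
\pm\, \partial\bar\alpha \otimes \eta \in H^t(F^jD(W)) \otimes_\Q H^m(Y, \sO_Y).
\]
This element is not zero.
\end{proof}

\subsection{Arbitrary singularities}
Suppose that the singular locus of $W$ is affine. A quasi-coherent sheaf
supported on it has no higher cohomology, and is zero if it has no sections.
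Lemma~\ref{lem:structure}(2) then gives
\begin{equation}\label{eqn:affine}
H^{i+1-r}(W, G^i) = \Gamma\big(W, \sH^{-r}(L^i_W)\big) \qquad \mbox{for } r \ge 1,
\end{equation}
and this group is non-zero whenever the sheaf $\sH^{-r}(L^i_W)$ is.

The cycle in the next proof is the one used to show that singular rings have
unbounded Hochschild homology \cite{AV}, \cite{BACH}.

\begin{lem}\label{lem:cycle}
Assume that $k$ is finitely generated over $\Q$ and that $W$ is singular. There
is an integer $e \ge 0$ such that $\sH^{-r}(L^{e+r}_W) \ne 0$ for all $r \ge 1$.
\end{lem}
\begin{proof}
Let $(A, \fm)$ be the local ring of a singular point. It is essentially of
finite type over $\Q$. So $L_{A/\Q}$ is represented by a complex
$\cdots \to P_1 \to P_0$ of finite free modules that is minimal, meaning that
its differential $d$ vanishes modulo $\fm$. We have $P_1 \ne 0$. Otherwise
$\Omega^1_{A/\Q}$ would be free and $H_1(L_{A/\Q})$ would vanish, making $A$
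formally smooth and hence regular. Let $e$ be the rank of $P_0$.

In characteristic zero, $\wedge^i L_{A/\Q}$ is represented by the graded
exterior power $\wedge^i P$, which is exterior on the even terms and symmetric
on the odd terms. This complex is again minimal. Let $\omega$ generate
$\wedge^e P_0$ and let $v$ be a basis vector of $P_1$. The element $\omega v^r$
has homological degree $r$ in $\wedge^{e+r}P$. It is a cycle, because
$\omega \wedge dv \in \wedge^{e+1}P_0 = 0$. It is non-zero modulo $\fm$, so it
is not a boundary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MT-2}]
By Proposition~\ref{prop:product}, it suffices to find $t$ such that $(j,t)$ is
active for infinitely many $j$. The scheme $W$ is defined over a finitely
generated subfield of $k$, and the hypothesis on its singular locus descends. By
Lemma~\ref{lem:basechange}, we may thus assume that $k$ is finitely generated,
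and in particular countable. With $e$ as in Lemma~\ref{lem:cycle},
\eqref{eqn:affine} gives
\begin{equation}\label{eqn:nonzero}
H^{e+1}(W, G^i) \ne 0 \qquad \mbox{for all } i > e.
\end{equation}

We show that $t = e$ or $t = e+1$ works. Suppose instead that neither $(j,e)$
nor $(j,e+1)$ is active for any $j \ge j_0$, where $j_0 > e+1$. Put
$V_j = H^e(W, \sN_j)$. The triangle \eqref{eqn:tower} then yields exact sequences
\[
0 \to V_j \to V_{j-1} \to H^{e+1}(W, G^{j-1}) \to 0 \qquad (j \ge j_0).
\]
By \eqref{eqn:nonzero}, the $V_j$ form a strictly decreasing chain of subspaces
of $V = V_{j_0}$. Consequently $\varprojlim_j V/V_j$ is uncountable.

On the other hand, $\holim_j \sN_j(W) = 0$ by Lemma~\ref{lem:structure}(1). The
Milnor sequence gives $\varprojlim^1_j V_j = 0$, so
$V \to \varprojlim_j V/V_j$ is surjective. But $V$ is countable. Indeed, by
\eqref{eqn:tower} and Lemma~\ref{lem:structure}(3), it has a finite filtration
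by subquotients of cohomology groups of coherent sheaves on $W$. This is a
contradiction.

The last assertion of the theorem follows, since \eqref{eqn:problem} holds on
smooth schemes.
\end{proof}

\section{The sharpness theorem}\label{sec:sharp}
To prove Theorem~\ref{thm:MT-3}, we need active pairs with prescribed $j$. By
Lemma~\ref{lem:basechange}, it is enough to find them for schemes over $\Q$.

\subsection{Classes of weight two}
In weight two, active pairs are supplied by the homology of the cotangent
complex itself.

\begin{lem}\label{lem:two}
Assume that $W$ has affine singular locus and that $\sH^{-r}(L^1_W) \ne 0$ for
some $r \ge 1$. Then $(2, 2-r)$ is active for $W$. Hence
$F^{r+2}_\tp \otimes \Q \not\subset F^3_\gamma \otimes \Q$ on $W \times E^{r+2}$.
\end{lem}
\begin{proof}
We have $H^{2-r}(W, G^1) \ne 0$ by \eqref{eqn:affine}. The complex
$\sN_1 = G^0$ lies in degrees $\ge 1$, so $H^{1-r}(W, \sN_1) = 0$. By
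\eqref{eqn:tower}, the map $H^{2-r}(W, G^1) \to H^{2-r}(W, \sN_2)$ is injective.
Now apply Proposition~\ref{prop:product}.
\end{proof}

The surface $S = \P(1,1,4)$ is the projective cone over the rational normal
quartic. Its only singular point is the origin of the affine chart
$\Spec \Q[s^4, s^3u, s^2u^2, su^3, u^4]$. Let $B$ be the integral projective
curve obtained by adding a smooth point to $\Spec \Q[u^5, u^6, u^7, u^8, u^9]$.
In both cases, denote the five displayed generators by $x_0, \ldots, x_4$.

\begin{lem}\label{lem:Hankel}
The sheaves $\sH^{-1}(L^1_S)$ and $\sH^{-1}(L^1_B)$ are non-zero.
\end{lem}
\begin{proof}
Write either affine chart as $\Spec \Q[x_0, \ldots, x_4]/I$. On it,
$\sH^{-1}(L^1)$ is the kernel of the map $I/I^2 \to \Omega^1_{\A^5}/I\Omega^1_{\A^5}$
given by differentiation. Let $h$ be the determinant of the matrix
$(x_{a+b})_{0 \le a,b \le 2}$. The $2 \times 2$ minors of this matrix lie in
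$I$. So $h$ and all its partial derivatives lie in $I$, and the class of $h$
belongs to the kernel. In both cases $I \subset (x_0, \ldots, x_4)^2$. Since $h$
is a non-zero cubic form, it does not lie in $I^2$.
\end{proof}

\begin{lem}\label{lem:unbounded}
The sheaf $\sH^{-r}(L^1_S)$ is non-zero for infinitely many $r$.
\end{lem}
\begin{proof}
Let $A$ be the local ring of the vertex. Let $P$ be a minimal complex of finite
free modules representing $L_{A/\Q}$, and let $b_r$ be the rank of $P_r$. The
residue field of $A$ is $\Q$, so $L_{\Q/A} \simeq (P \otimes_A \Q)[1]$. In
characteristic zero, $\Tor^A_*(\Q,\Q)$ is the free graded-commutative algebra on
the homology of $L_{\Q/A}$ \cite[\S~7]{Quillen}.

The elements $x_0, x_4$ form a regular sequence in $A$, and are part of a
minimal generating set of its maximal ideal. The quotient is
$\bar{A} = \Q[x_1,x_2,x_3]/(x_1,x_2,x_3)^2$, whose Poincar\'e series is
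$1/(1-3z)$. That of $A$ is obtained by multiplying by $(1+z)^2$
\cite[\S~3.3]{Avramov}. Therefore
\begin{equation}\label{eqn:Poincare}
\prod_{r\ {\rm even}} (1+z^{r+1})^{b_r} \prod_{r\ {\rm odd}} (1-z^{r+1})^{-b_r}
= \frac{(1+z)^2}{1-3z}.
\end{equation}

Suppose that $P$ is exact in all large degrees. Then so is
$\bar{P} = P/(x_0,x_4)P$. Let $\fm$ be the maximal ideal of $\bar{A}$. Minimality
and $\fm^2 = 0$ give $d(\bar{P}_{r+1}) \subset \fm\bar{P}_r \subset \ker(d)$, and
both inclusions are equalities for large $r$. Hence
$\bar{P}_{r+1}/\fm\bar{P}_{r+1} \cong \fm\bar{P}_r$, that is, $b_{r+1} = 3b_r$.
Thus $b_r = \lambda 3^r$ for some $\lambda \ge 0$ and all large $r$.

If $\lambda = 0$, the left side of \eqref{eqn:Poincare} has no pole at
$z = 1/3$, which is absurd. Suppose that $\lambda > 0$. All factors in
\eqref{eqn:Poincare} have non-negative coefficients, so we may evaluate at
$0 < z < 1/3$. The logarithm of the left side is at least
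$\frac{1}{2}\sum_r b_r z^{r+1}$. As $z \to 1/3$, this grows like a positive
multiple of $1/(1-3z)$. The logarithm of the right side grows only like
$-\log(1-3z)$, which is again a contradiction.
\end{proof}

\subsection{The optimal bounds}
We can now combine these examples with Theorem~\ref{thm:injective}.

\begin{proof}[Proof of Theorem~\ref{thm:MT-3}]
The equality in (1) and the inclusion in (2) follow from cases (2) and (3) of
Theorem~\ref{thm:injective}, exactly as in the proof of
Theorem~\ref{thm:MT-1}. The rest of (1) follows from Lemmas~\ref{lem:two},
\ref{lem:Hankel} and \ref{lem:unbounded}.

To see that (2) is optimal, take $W = \Spec A$ with
$A = \Q[\epsilon]/(\epsilon^2)$. Its cotangent complex is $Av \to A\,d\epsilon$,
with $v \mapsto 2\epsilon\, d\epsilon$. For $j \ge 2$, the element
$\epsilon v^{j-1}$ is a non-zero cycle of $L^{j-1}_W$ in the top homological
degree $j-1$. So $H^1(W, G^{j-1}) \ne 0$ by \eqref{eqn:affine}. All $G^i$ lie in
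degrees $\ge 1$, so $H^0(W, \sN_{j-1}) = 0$. By \eqref{eqn:tower}, the pair
$(j,1)$ is active. Proposition~\ref{prop:product} now shows that
$F^{2j-1}_\tp \otimes \Q \not\subset F^{j+1}_\gamma \otimes \Q$ on the local
complete intersection $W_k \times E^{2j-1}$.

For (3), we have seen that \eqref{eqn:problem} fails with $n = 3$ on
\[
\Spec k[\epsilon] \times E^3, \qquad B_k \times E^3 \qquad \mbox{and} \qquad
S_k \times E^3 .
\]
These are projective of dimensions three, four and five. The second is integral
and the third is normal. Conversely, the singular locus has dimension at most
two on any $k$-scheme of dimension at most two, on any reduced one of dimension
at most three, and on any normal one of dimension at most four.
Theorem~\ref{thm:MT-1} applies to all of these.
\end{proof}

\begin{remk}
In the last three examples, $\dim(\Sigma) = \cd(\Sigma) = 3$. The bound on
$\dim(\Sigma)$ in Theorem~\ref{thm:MT-1} is therefore optimal. We do not decide
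whether \eqref{eqn:problem} always holds when $\cd(\Sigma) = 2$ and
$\dim(\Sigma) \ge 3$. In that case Theorem~\ref{thm:injective}(4) gives
$F^{n+1}_\tp K_0(X)_\Q \subset F^n_\gamma K_0(X)_\Q$.
\end{remk}

\end{document}
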